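\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\wh}{\widehat}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem*{cor}{Corollary}

\begin{document}
\title[Minimal rational tangents of small codimension]
{Fano manifolds whose minimal rational tangents have small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract.} Let $X$ be a Fano manifold of dimension $n$
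and Picard number one whose variety of minimal rational tangents at a
general point is smooth of codimension $c$. It is known that $X$ is a
projective space if $c=0$, and a quadric if $c=1$ and $n\geq 4$. We
prove that $X$ has index $n+1-c$ whenever $c\geq 2$ and $n\geq 3c$.
This gives the complete list of such manifolds for $c=2$, $n\geq 6$
and for $c=3$, $n\geq 9$. The result follows from a structure theorem
valid in any Picard number, which we obtain from the monodromy of
chains of two minimal rational curves.

\section*{Introduction}

Let $X$ be a complex projective manifold of dimension $n$ and let
$\cK$ be a {\em family of minimal rational curves} on $X$, that is, an
irreducible component of the space of rational curves whose members
through a general point $x$ form a non-empty projective variety. The
tangent directions of these members form the {\em variety of minimal
rational tangents} $\cC_x\subset \PP(T_xX)$. If $c$ is its
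codimension, the curves have anticanonical degree $n+1-c$.

Two values of $c$ are well understood. If $c=0$, then $X\simeq\PP^n$
by Cho, Miyaoka and Shepherd-Barron \cite{CMS02}. If $c=1$, $n\geq 4$
and $\cC_x$ is smooth, Hwang \cite{Hwa13} proved that $X$ is
birational to the quotient of an explicit variety by a finite group,
and that $X$ is a quadric when its Picard number is one. See
\cite{Miy04}, \cite{CD15} and \cite{DH17} for other results on curves
of degree $n$. In higher codimension, lengths of chains of curves have
been studied for $c=2$ in \cite{Wat11}, and varieties $\cC_x$ of
complete intersection type in \cite{FH18} and \cite{Li26}. As far as
we know, no classification depending only on the codimension of a
smooth $\cC_x$ was available for any $c\geq 2$. We prove the following.

\begin{theo}\label{fano}
Let $X$ be a Fano manifold of dimension $n$ and Picard number one, and
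let $H$ be the ample generator of $\Pic(X)$. Let $\cK$ be a family of
minimal rational curves such that $\cC_x$ is smooth of codimension
$c\geq 2$ for general $x$. If $n\geq 3c$, then the members of $\cK$
have degree one with respect to $H$. In particular,
$$-K_X=(n+1-c)H.$$
\end{theo}

Nothing is assumed about the equations of $\cC_x$, about the way it
varies with $x$, or about the rational curves which miss the general
point. Recall that it is an old problem to find curves of degree one
on a Fano manifold of Picard number one \cite[V.1.13]{Kol96}. Combined
with the work of Fujita and Mukai, Theorem~\ref{fano} yields two lists.

\begin{cor}
Let $X$ be a Fano manifold of dimension $n$ and Picard number one.
\begin{enumerate}
\item[(i)] For $n\geq 6$, $X$ has a family of minimal rational curves
whose general $\cC_x$ is smooth of codimension two if and only if $X$
is a cubic hypersurface, a complete intersection of two quadrics, a
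double cover of $\PP^n$ branched along a quartic, or the Grassmannian
$G(2,5)$.
\item[(ii)] For $n\geq 9$, $X$ has such a family with $\cC_x$ smooth
of codimension three if and only if $X$ is a complete intersection of
type $(4)$, $(2,3)$ or $(2,2,2)$, a double cover of $\PP^n$ branched
along a sextic, a double cover of a smooth quadric branched along a
quartic section, the spinor tenfold, or a hyperplane section of the
spinor tenfold.
\end{enumerate}
\end{cor}

In the four cases of (i), $\cC_x$ is respectively a complete
intersection of type $(2,3)$, $(2,2)$, $(3,4)$ (see \cite{HK13}), and
the Segre variety $\PP^1\times\PP^2$. So {\em Hartshorne's conjecture
in codimension two holds for the varieties of minimal rational
tangents of Fano manifolds of Picard number one}.

Theorem~\ref{fano} will be deduced from a statement in which the
Picard number is arbitrary, and where a finite group appears as it
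does in Hwang's theorem. A hyperplane is said to be tangent to $\cC_x$
along a subset if it contains the embedded tangent space at each point
of that subset.

\begin{theo}\label{general}
Let $X$ be a complex projective manifold of dimension $n$, with a
family $\cK$ of minimal rational curves. Assume that, for general $x$,
the variety $\cC_x$ is smooth of codimension $c\geq 2$ and that
\begin{enumerate}
\item[$(*)$] no hyperplane is tangent to $\cC_x$ along a subvariety of
dimension at least $n-2c$.
\end{enumerate}
Then there is a Zariski open subset $V\subset X$, containing all
members of $\cK$ through a general point, such that{\rm :}
\begin{enumerate}
\item[(i)] the group $\pi_1(V)$ is finite,
\item[(ii)] the Picard group of the universal cover of $V$ is
generated by one line bundle, which has degree one on the lifts of
these curves.
\end{enumerate}
\end{theo}

By a theorem of Zak, $(*)$ holds when $\cC_x$ is irreducible,
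non-degenerate and $n\geq 3c$. When every hyperplane is tangent at
finitely many points only, $n\geq 2c+1$ is enough. The smoothness of
$\cC_x$ is not automatic (\cite{CD15}, \cite{HK15}) and our proof
needs it. The Corollary also leaves open codimension two for $n\leq 5$
and codimension three for $n\leq 8$.

The idea is as follows. A line bundle of degree $e$ on the curves has
a canonical $e$-th root along each chain of two curves. These roots
define a finite cover, which is \'etale by $(*)$. Looking at the chains
whose two ends coincide, we find at least $e$ sheets, and this forces
the root to exist globally. Three of the tools come from elsewhere. The
evaluation map is lifted to the blow-up of a point as in \cite{CMS02}
and \cite{Keb02b}. We pass to $\CC^*$-bundles as in Deligne's form of
the connectedness theorem \cite{FL81}. For the monodromy of chains of
curves, compare \cite{Kol15}.

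\section{Notation}

We work over $\CC$, and $\PP(E)$ is the space of lines in $E$. Our
reference for rational curves is \cite[II.2, II.3]{Kol96}. In
particular $\cK$ is a component of the normalized space
${\rm RatCurves}^n(X)$. Its universal family $\cU\to\cK$ is a smooth
$\PP^1$-fibration, with evaluation map $\ev:\cU\to X$. We call the
fibers of $\cU\to\cK$ the {\em members} of $\cK$.

\smallskip

For general $x$, all members through $x$ are free and $\ev^{-1}(x)$ is
smooth, projective and of pure dimension. By Kebekus
\cite[Theorems 3.3 and 3.4]{Keb02a}, these members are immersed at $x$
and the tangent map $\ev^{-1}(x)\to\cC_x$ is a finite morphism. It is
birational by Hwang and Mok \cite[Theorem 1]{HM04}. Hence it is an
isomorphism when $\cC_x$ is smooth. We put
$$p=\dim\cC_x=n-1-c.$$
In both theorems $n>2c$ (for Theorem~\ref{general}, apply $(*)$ to a
hyperplane tangent at one point). Thus $2p\geq n-1$, so any two
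components of $\cC_x$ would meet, and $\cC_x$ is irreducible.

\smallskip

Choose a dense open subset $U\subset X$ over which $\ev$ is projective
and whose points are all general in the above sense. Replace $\cK$ by
the open subset of members which meet $U$, and set $V=\ev(\cU)$. Then:
\begin{enumerate}
\item[(a)] $V$ is a smooth connected quasi-projective variety of
dimension $n$, and $\ev:\cU\to V$ is smooth and surjective. Moreover
$\cK=\cH/\Aut(\PP^1)$ and $\cU=(\cH\times\PP^1)/\Aut(\PP^1)$, where
$\cH$ is an irreducible open subset of $\Hom(\PP^1,V)$ consisting of
free maps birational onto their images.
\item[(b)] Every member meets the open subset $U\subset V$.
\item[(c)] The map $\ev$ is projective over $U$. For every $x\in U$,
the tangent map identifies $\ev^{-1}(x)$ with a smooth irreducible
subvariety $\cC_x\subset\PP(T_xV)$ of codimension $c\geq 2$.
\end{enumerate}
These properties pass to any connected finite \'etale cover $V'\to V$,
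endowed with the lifts of the members. Indeed, the new universal
family is $\cU\times_VV'$, which is irreducible because $\ev$ is
smooth with irreducible general fiber. The varieties $\cC_x$ are
unchanged.

\smallskip

Let $u\in\cU$ and let $f:\PP^1\to V$ be the member containing $u$. We
denote by $P_u\subset T_{\ev(u)}V$ the fiber at $u$ of the sum of the
summands of positive degree of $f^*T_V$. Suppose that $x=\ev(u)$ lies
in $U$. On the space of maps sending $u$ to $x$, the differential of
$f\mapsto f'(u)$ has image $P_u$ and kernel $H^0(f^*T_V(-2u))$. By
(c), this kernel is reduced to the line $H^0(T_{\PP^1}(-2u))$.
Therefore $\PP(P_u)$ is the embedded tangent space of $\cC_x$ at $u$,
and
\begin{equation}\label{standard}
f^*T_V\simeq\cO(2)\oplus\cO(1)^{\oplus p}\oplus\cO^{\oplus c}
\end{equation}
(see also \cite[\S 1]{Hwa01}). By (b), every member satisfies
(\ref{standard}).

\smallskip

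Finally, we recall Zak's theorem on tangencies \cite[Chapter I]{Zak93}:
if $Z\subsetneq\PP^N$ is smooth, irreducible and non-degenerate, the
locus along which a hyperplane is tangent to $Z$ has dimension at most
$N-1-\dim Z$.

\section{Chains of two minimal rational curves}

This section contains the proof of Theorem~\ref{general}. We only use
(a), (b), (c) and, from \S\ref{roots} on, condition $(*)$.

\subsection{The variety of chains}

Set
$$S=\{(u,u')\in\cU\times_{\cK}\cU \ |\ \ev(u)\in U\},$$
and define $a:S\to U$ and $b:S\to V$ by $a(u,u')=\ev(u)$ and
$b(u,u')=\ev(u')$. The first projection $q:S\to\ev^{-1}(U)$ is a
$\PP^1$-fibration with a section $\Sigma=\{u=u'\}$. The variety $S$
has dimension $n+p+1$, the map $a$ is smooth and projective, and $b$
is smooth with irreducible fibers over $U$.

For $x\in U$, put $S_x=a^{-1}(x)$ and $\Sigma_x=\Sigma\cap S_x$. Let
$b_x:S_x\to V$ be the restriction of $b$. It contracts $\Sigma_x$ to
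$x$, and its image $Z_x$ is the projective variety swept out by the
members through $x$. We say that $x,y\in U$ are {\em joined} if
$y\in Z_x$. This relation is symmetric. Joined pairs form a subset of
$U\times U$ of dimension at most $n+p+1=2n-c$.

\begin{lemm}\label{diff}
At a point $(u,u')\in S\setminus\Sigma$, the differential $db$ maps
$\ker da$ isomorphically onto $P_{u'}$, and $da$ maps $\ker db$
isomorphically onto $P_u$. In particular $b_x$ is an immersion outside
$\Sigma_x$.
\end{lemm}

\begin{proof}
The tangent space of $S$ is $H^0(f^*T_V)/H^0(T_{\PP^1}(-u-u'))$, and
$da$, $db$ are the evaluations at $u$, $u'$. The statement can now be
read on (\ref{standard}).
\end{proof}

The variety of chains is
$$W=\{(s_1,s_2)\in S\times S\ |\ b(s_1)=b(s_2)\}.$$
It is smooth over $V$ with irreducible general fiber. So it is smooth
and irreducible, of dimension $n+2p+2=3n-2c$. The map
$$g:W\to U\times U,\qquad g(s_1,s_2)=(a(s_1),a(s_2)),$$
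is projective, and its fiber over $(x,y)$ is $S_x\times_VS_y$.

\begin{lemm}\label{image}
Let $r=\dim(P_u+P_v)$, where $u,v$ are general points of $\cC_z$ and
$z$ is general in $U$. Then $g(W)$ has dimension $n+r$, and the
non-empty fibers of $g$ have dimension at least $2p+2-r$. If the
general $\cC_z$ is not a linear subspace, a general pair in $g(W)$ is
not joined.
\end{lemm}

\begin{proof}
By Lemma~\ref{diff}, the kernel of $dg$ at a general point
$((u_1,u_1'),(u_2,u_2'))$ of $W$ is isomorphic to
$P_{u_1'}\cap P_{u_2'}$, which has dimension $2p+2-r$. This gives the
first two assertions. If $\cC_z$ is not linear, then $r>p+1$, so the
dimension of $g(W)$ exceeds that of the set of joined pairs.
\end{proof}

\begin{lemm}\label{contact}
Let $x,y\in U$ be two points which are not joined, and let $\Phi$ be a
closed subvariety of $g^{-1}(x,y)$. Suppose that
$(\alpha,\beta)\in T_x^*V\oplus T_y^*V$ vanishes on the image of $dg$
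at every point of $\Phi$. Then $\alpha$ vanishes on $P_u$ for all $u$
in a subvariety of $\cC_x$ of dimension $\dim\Phi$. The same holds for
$\beta$ and $\cC_y$.
\end{lemm}

\begin{proof}
Take $w=(s_1,s_2)\in\Phi$, and write $s_1=(u,u')$ and $z=b(s_1)$.
Since $z\in Z_x\cap Z_y$, we have $z\neq x$ and $z\neq y$. So neither
$s_1$ nor $s_2$ lies in $\Sigma$. For $v\in\ker db_{s_1}$, the vector
$(v,0)$ is tangent to $W$. By Lemma~\ref{diff}, the image of $dg_w$
contains $P_u\oplus 0$, hence $\alpha$ vanishes on $P_u$.

It remains to see that the map $\Phi\to\cC_x$, $w\mapsto u$, has
finite fibers. The member containing $u$ passes through $x\notin Z_y$,
so only finitely many of its points $u'$ are sent into $Z_y$. For each
of them there are finitely many choices of $s_2$, because $b_y$ is
proper and is an immersion outside $\Sigma_y$. The statement on
$\beta$ follows by symmetry.
\end{proof}

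The next lemma concerns the chains whose two ends coincide. It relies
on the tangent map being an embedding.

\begin{lemm}\label{open}
Let $x\in U$ and let $\Delta_x$ be the diagonal of $S_x\times S_x$.
The subset
$$K_x=(\Sigma_x\times\Sigma_x)\cup\Delta_x$$
is open and closed in $g^{-1}(x,x)$ for the classical topology.
\end{lemm}

\begin{proof}
It is clearly closed. Choose coordinates on $V$ centered at $x$, and
local coordinates $(u,t)$ on $S_x$ in which $\Sigma_x=\{t=0\}$. Then
$b_x(u,t)=t\,v(u,t)$, where $v(u,0)$ is a non-zero vector representing
$u\in\cC_x$. So, near $\Sigma_x$, the map $b_x$ lifts to a map
$\tilde b$ into the blow-up of $V$ at $x$. The members are sent to
curves transverse to the exceptional divisor $\PP(T_xV)$, and
$\tilde b$ restricts on $\Sigma_x$ to the embedding
$\cC_x\subset\PP(T_xV)$. Thus $\tilde b$ is an immersion at the points
of the compact set $\Sigma_x$, and is injective on this set. It is
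therefore injective on a neighborhood $\Omega$ of $\Sigma_x$, which we
may choose such that $\Omega\cap b_x^{-1}(x)=\Sigma_x$.

Two points of $\Omega$ with the same image in $V$ are then equal, or
both in $\Sigma_x$. This shows that $K_x$ is a neighborhood of
$\Sigma_x\times\Sigma_x$ in $g^{-1}(x,x)$. It is also a neighborhood of
each $(s,s)$ with $s\notin\Sigma_x$, since $b_x$ is injective near $s$
by Lemma~\ref{diff}.
\end{proof}

\subsection{Roots of line bundles}\label{roots}

From now on and until the end of this section, we assume that $(*)$
holds for every $x\in U$. In particular $\cC_x$ is not linear: a
hyperplane containing it would be tangent along a variety of dimension
$p\geq n-2c$.

\begin{prop}\label{finite}
The map $g$ is surjective, and $\pi_1(V)$ is finite.
\end{prop}

\begin{proof}
Suppose that $r<n$. At a general point $(x,y)$ of $g(W)$, choose a
non-zero covector $(\alpha,\beta)$ conormal to $g(W)$. By
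Lemma~\ref{image}, the points $x$ and $y$ are not joined, and
$g^{-1}(x,y)$ has dimension at least $2p+2-r>n-2c$. Lemma~\ref{contact}
then contradicts $(*)$. So $r=n$ and the projective map $g$ is
surjective.

Fix $x\in U$ and consider the smooth irreducible variety
$$W'=\{(s,(u',u))\in S_x\times(\cU\times_{\cK}\cU)\ |\
b_x(s)=\ev(u')\}.$$
The map $h:W'\to V$ given by $\ev(u)$ is dominant, because $g$ is
surjective. Hence $h_*\pi_1(W')$ has finite index in $\pi_1(V)$
\cite[2.10]{Kol95}. Now forgetting $u$ makes $W'$ a $\PP^1$-fibration
with the section $\{u=u'\}$, on which $h$ factors through $b_x$. In
the same way, $S_x$ is a $\PP^1$-fibration with a section on which
$b_x$ is constant. Since these sections carry the fundamental groups,
$h_*\pi_1(W')$ is trivial.
\end{proof}

Let $L$ be a line bundle on $V$ of degree $e>0$ on the members. We
write $\wh V$ for the complement of the zero section in $L$, and
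$\wh U$ for the part of $\wh V$ lying over $U$. The line bundle
$$M=\cO_S(\Sigma)\otimes q^*\bigl(\cO_S(-\Sigma)|_\Sigma\bigr)$$
has degree one on the fibers of $q$, and has a canonical trivialization
$\varepsilon$ along $\Sigma$. The bundle $\Hom(a^*L,b^*L)$ has degree
$e$ on these fibers, and is trivialized along $\Sigma$ by the identity.
A line bundle which is trivial on the fibers of $q$ is the pull-back of
its restriction to $\Sigma$. So there is a unique isomorphism
\begin{equation}\label{root}
M^{e}\simeq\Hom(a^*L,b^*L)\qquad
\mbox{sending $\varepsilon^{e}$ to $\id$ along $\Sigma$.}
\end{equation}

Let $\eta$ be the line bundle on $W$ whose fiber at $w=(s_1,s_2)$ is
$M_{s_1}\otimes M_{s_2}^{-1}$. If $g(w)=(x,y)$, then (\ref{root})
identifies $\eta_w^{e}$ with $\Hom(L_x,L_y)$. Define
$$\wh W=\{(w,\xi,t)\ |\ w\in W,\ \xi\in L_x\setminus\{0\},\
t\in\eta_w\setminus\{0\}\}$$
and
$$\wh g:\wh W\to\wh U\times\wh U,\qquad
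\wh g(w,\xi,t)=(\xi,t^{e}(\xi)).$$
Being a $(\CC^*)^2$-bundle over $W$, the variety $\wh W$ is smooth and
irreducible. It is also an \'etale cover of degree $e$ of
$W\times_{U\times U}(\wh U\times\wh U)$, so $\wh g$ is projective and
surjective. Consider its Stein factorization
$$\wh W\longrightarrow Y\stackrel{\nu}{\longrightarrow}
\wh U\times\wh U.$$
The variety $Y$ is normal and irreducible, and the points of a fiber
of $\nu$ correspond to the connected components of the fiber of
$\wh g$.

\begin{prop}\label{cover}
The finite map $\nu$ has the following properties{\rm :}
\begin{enumerate}
\item[(i)] it is \'etale,
\item[(ii)] its degree is at least $e$,
\item[(iii)] it has a continuous section $\delta$ over the diagonal of
$\wh U\times\wh U$, such that $\delta(\xi)$ is the image of
$((s,s),\xi,1)$ for all $\xi\in L_x\setminus\{0\}$ and $s\in\Sigma_x$.
\end{enumerate}
\end{prop}

\begin{proof}
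(i) Suppose not. By purity of the branch locus, $\nu$ is ramified along
a divisor. Let $\zeta$ be a general point of this divisor, and let
$(x,y)$ be its image in $U\times U$. Then $Y$ is smooth at $\zeta$.
Moreover $x$ and $y$ are not joined, since joined pairs have
codimension at least $c\geq 2$. Choose a non-zero covector $\theta$ at
$\nu(\zeta)$ which vanishes on the image of $d\nu_\zeta$.

Let $\wh\Phi$ be an irreducible component of the fiber of $\wh W\to Y$
over $\zeta$. Its dimension is at least $\dim\wh W-\dim Y=n-2c$, and
$\theta$ vanishes on the image of $d\wh g$ along $\wh\Phi$. The map
$\wh g$ induces \'etale maps from the fibers of $\wh W\to W$ to those
of $\wh U\times\wh U\to U\times U$. Hence $\theta$ is the pull-back of
a non-zero covector $(\alpha,\beta)$ at $(x,y)$. As $\wh W\to W$ is a
submersion, $(\alpha,\beta)$ vanishes on the image of $dg$ along the
image $\Phi$ of $\wh\Phi$ in $W$. The map $\wh\Phi\to\Phi$ is finite,
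so $\dim\Phi\geq n-2c$. Since $\alpha$ or $\beta$ is non-zero,
Lemma~\ref{contact} contradicts $(*)$.

\smallskip

(ii) Fix $x\in U$ and $\xi\in L_x\setminus\{0\}$. Define a section
$t_0$ of $\eta$ over $K_x$ by
$$t_0(s_1,s_2)=\varepsilon(s_1)\otimes\varepsilon(s_2)^{-1}
\ \mbox{ on }\Sigma_x\times\Sigma_x,\qquad
t_0=1\ \mbox{ on }\Delta_x.$$
The two formulas agree on the intersection, so $t_0$ is continuous. By
(\ref{root}), $t_0^{e}=\id_{L_x}$. The fiber $\wh g^{-1}(\xi,\xi)$ is
the set of pairs $(w,t)$ with $w\in g^{-1}(x,x)$ and
$t^{e}=\id_{L_x}$. Its part lying over $K_x$ is thus the disjoint union
of the graphs of the $e$ sections $\omega t_0$, where $\omega^e=1$. By
Lemma~\ref{open}, each graph is open and closed in the fiber. So this
fiber has at least $e$ connected components.

\smallskip

(iii) The map $\Sigma\times_U\wh U\to Y$ induced by
$(s,\xi)\mapsto((s,s),\xi,1)$ sends the connected set
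$\Sigma_x\times\{\xi\}$ into the finite set $\nu^{-1}(\xi,\xi)$. It is
therefore constant on the fibers of the proper surjective map
$\Sigma\times_U\wh U\to\wh U$, and descends to $\wh U$.
\end{proof}

\begin{prop}\label{power}
If $V$ is simply connected, then $L$ is the $e$-th power of a line
bundle on $V$.
\end{prop}

\begin{proof}
Let $D_1,\ldots,D_k$ be the components of codimension one of
$V\setminus U$, and let $\wh D_i$ be their inverse images in $\wh V$.
By (a) and (b), $\ev^{-1}(D_i)$ is a non-empty reduced divisor which
contains no member, so it dominates $\cK$. The inverse image of a
subset of codimension two does not dominate $\cK$. Hence a general
member $\Gamma\simeq\PP^1$ meets every $D_i$, and it meets
$V\setminus U$ only at smooth points and transversally. Fix such a
member, a point $u\in\Gamma$ with $x=\ev(u)\in U$, and
$\xi\in L_x\setminus\{0\}$.

Put $G=\pi_1(\wh U,\xi)$. By Proposition~\ref{cover}, the group
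$G\times G$ acts transitively on the set $\nu^{-1}(\xi,\xi)$, which has
at least $e$ elements, and the diagonal subgroup fixes $\delta(\xi)$.
It follows that $\{1\}\times G$ acts transitively, and that
$$N=\{\gamma\in G\ |\ (1,\gamma)\mbox{ fixes }\delta(\xi)\}$$
is a {\em normal} subgroup of $G$, of index at least $e$.

We claim that $N$ contains a meridian around each $\wh D_i$. Embed
$\Gamma$ in $S_x$ by $u'\mapsto(u,u')$, and let $T$ be the complement
of the zero section in $M|_\Gamma$, with base point
$\varepsilon(u,u)$. By (\ref{root}), we have a map
$$\varphi:T\to\wh V,\qquad \varphi(m)=m^{e}(\xi),$$
which lies over $\ev:\Gamma\to V$ and sends the base point to $\xi$.
On the connected open set $T^\circ=\varphi^{-1}(\wh U)$, the map
$m\mapsto(\xi,\varphi(m))$ lifts to $\wh W$: send $m\in M_{(u,u')}$ to
$$\Bigl(\bigl((u,u'),(u',u')\bigr),\ \xi,\
m\otimes\varepsilon(u',u')^{-1}\Bigr).$$
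The induced map $T^\circ\to Y$ sends the base point to $\delta(\xi)$.
So $N$ contains $\varphi_*\pi_1(T^\circ)$. Take a point of $\Gamma$
over $D_i$, and a small disc in $T$ transverse to the fiber over this
point. Its image by $\varphi$ is a disc transverse to $\wh D_i$, which
proves the claim.

The kernel of the surjection $G\to\pi_1(\wh V)$ is normally generated
by these meridians. Therefore $G/N$ is a quotient of $\pi_1(\wh V)$,
and $\pi_1(\wh V)$ has at least $e$ elements. On the other hand, $V$ is
simply connected, so the homotopy sequence of $\wh V\to V$ shows that
$\pi_1(\wh V)$ is the cokernel of
$$c_1(L):\pi_2(V)=H_2(V,\ZZ)\longrightarrow\ZZ.$$
The image of this map contains $L\cdot\Gamma=e$, so it equals $e\ZZ$.
Thus $c_1(L)$ is divisible by $e$ in
$H^2(V,\ZZ)=\Hom(H_2(V,\ZZ),\ZZ)$. We conclude by the Kummer sequence,
which embeds $\Pic(V)/e\Pic(V)$ in $H^2(V,\ZZ/e\ZZ)$.
\end{proof}

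\subsection{Proof of Theorem \ref{general}}

Construct $U$ and $V$ as in Section~1, with $U$ small enough for $(*)$
to hold at all of its points. Assertion (i) is
Proposition~\ref{finite}. The universal cover $V'$ of $V$ is then a
finite \'etale cover, so it satisfies (a), (b), (c) and $(*)$.
Proposition~\ref{power}, applied to an ample line bundle on $V'$, gives
a line bundle $H$ of degree one on the members.

Let $A$ be a line bundle on $V'$ of degree zero on the members. For
every $e>0$, the bundle $A\otimes H^{e}$ is an $e$-th power by
Proposition~\ref{power}, hence so is $A$. But $\Pic(V')$ is finitely
generated: it is a quotient of the Picard group of a smooth projective
compactification of $V'$, and such a compactification is simply
connected. Therefore $A$ is trivial, and $\Pic(V')=\ZZ H$. \qed

\section{Proof of Theorem~\ref{fano} and of its Corollary}

Let $X$ and $\cK$ be as in Theorem~\ref{fano}, and keep the notation of
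Section~1 and \S 2.1. The following fact is due to Hwang and Mok
(\cite[\S 1]{HM99}, \cite[\S 2]{Hwa01}). In our range it follows
quickly from the lemmas above, so we include a proof.

\begin{lemm}\label{span}
For general $x$, the variety $\cC_x$ is non-degenerate.
\end{lemm}

\begin{proof}
After shrinking $U$, the linear spans of the $\cC_x$ define a subbundle
$E\subset T_U$. Suppose that its rank $m$ is less than $n$. We first
show that through a general point there passes an algebraic subvariety
of dimension $m$ tangent to $E$. If $\cC_x=\PP(E_x)$, the varieties
$Z_x$ have this property by Lemma~\ref{diff}.

Otherwise, let $(x,y)$ be a general point of $R=g(W)$, and let
$(\alpha,\beta)$ be conormal to $R$ at this point. In
Lemma~\ref{image} we have $r\leq m$. So $x$ and $y$ are not joined, and
$$\dim g^{-1}(x,y)\geq 2p+2-m>m-2-p,$$
because $3p+4=3n-3c+1>2n$. Lemma~\ref{contact} and Zak's theorem,
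applied in $\PP(E_x)$ and in $\PP(E_y)$, show that $\alpha$ vanishes on
$E_x$ and $\beta$ on $E_y$. Hence $T_{(x,y)}R$ contains
$E_x\oplus E_y$. The fiber $R_x$ of the first projection $R\to U$ is
smooth at $y$, of dimension $r\leq m$, and its tangent space contains
$E_y$. So $T_yR_x=E_y$, and the varieties $R_x$ have the required
property.

Thus $E$ is a foliation with algebraic leaves, and it is tangent to the
fibers of a non-constant rational map from $X$ to a projective space. A
general member of $\cK$ is tangent to $E$, so it is contracted. It also
avoids the indeterminacy locus, which has codimension at least two. It
is then disjoint from some non-zero effective divisor, which is
impossible when the Picard number is one.
\end{proof}

By Lemma~\ref{span} and Zak's theorem, a hyperplane is tangent to the
general $\cC_x$ along a set of dimension at most $c-1$, and
$c-1<n-2c$. So Theorem~\ref{general} applies. The open set $V$ contains
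complete curves, and every prime divisor of $X$ is ample, hence
$X\setminus V$ has codimension at least two. Since Fano manifolds are
simply connected, $V$ is its own universal cover, and
$\Pic(V)=\Pic(X)$. The generator $H$ therefore has degree one on the
members, whose anticanonical degree is $n+1-c$. This proves
Theorem~\ref{fano}. \qed

\medskip

\noindent {\it Proof of the Corollary.} Suppose first that $X$ has a
family as in (i) or (ii). By Theorem~\ref{fano}, its index is $n-1$ or
$n-2$.

\begin{enumerate}
\item[$\bullet$] The Fano manifolds of Picard number one, dimension
$n\geq 9$ and index $n-2$ are exactly those listed in (ii), by Mukai
\cite{Muk89} and Mella \cite{Mel99}.

\item[$\bullet$] The Fano manifolds of Picard number one, dimension
$n\geq 6$ and index $n-1$ are, by Fujita \cite{Fuj90}, those listed in
(i) and the sextic hypersurfaces
$$w^2=F(x_0,\ldots,x_{n-1},y)\quad\mbox{in }\ \PP(1^n,2,3).$$
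\end{enumerate}

We must discard these sextics. For a general one this is done in
\cite{HK15}, and the following count applies to all of them. Let $x$ be
a general point, so that $x_0\neq 0$ and $w\neq 0$ at $x$. Parametrize
a curve of degree one through $x$ by a coordinate $t$ which vanishes at
$x$ and is infinite at the zero of $x_0$. It is unique up to a scalar.
In the chart $x_0=1$, the curve reads
$$x_i=a_i+v_it,\qquad y=y_0+y_1t+y_2t^2,\qquad
w=w_0+w_1t+w_2t^2+w_3t^3,$$
with fixed constant terms. The coefficients of $t$, $t^2$, $t^3$ in the
equation of $X$ determine $w_1$, $w_2$, $w_3$. The remaining
coefficients are weighted homogeneous polynomials $F_4$, $F_5$, $F_6$
of degrees $4$, $5$, $6$ in the $n+1$ variables
$v_1,\ldots,v_{n-1},y_1,y_2$, where $y_2$ has weight two. Their zero
scheme in $\CC^{n+1}\setminus\{0\}$ is smooth of dimension $n-2$,
because the curves are free. It is connected, being a punctured
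complete intersection cone of dimension at least two. Its quotient by
$\CC^*$ is therefore $\ev^{-1}(x)$, and the tangent map is given by
$(v_1,\ldots,v_{n-1},y_1)$. The six polynomials $F_j$ and
$\partial F_j/\partial y_2$ vanish at the origin. As $n+1\geq 7$, they
have another common zero. There, $\partial/\partial y_2$ is a tangent
vector killed by the projection to $(v_1,\ldots,v_{n-1},y_1)$. So the
tangent map is not an immersion, and $\cC_x$ is singular.

Conversely, let $X$ belong to one of the two lists, and let $n+1-c$ be
its index. It is covered by rational curves of anticanonical degree at
most $n+1<2(n+1-c)$, that is, by curves of degree one. These form
families of minimal rational curves with $\cC_x$ of codimension $c$. In
every case $|H|$ defines a morphism $\psi:X\to\PP^N$ which is an
immersion at a general point $x$, and which sends our curves to lines.
A curve through $x$ is determined by its line, so the tangent map is
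injective. Moreover $f^*T_X$ is a subsheaf of
$(\psi\circ f)^*T_{\PP^N}\simeq\cO(2)\oplus\cO(1)^{\oplus N-1}$, so
$h^0(f^*T_X(-2))=1$ and the tangent map is an immersion. Hence $\cC_x$
is smooth. \qed

\end{document}
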